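\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,xcolor,mdframed}
\usepackage[colorlinks,linkcolor=red!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{problem}{Problem}
\newtheorem*{remark*}{Remark}
\newtheorem{mdresult}{Result}
\newenvironment{result}
{\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]\begin{mdresult}}
{\end{mdresult}\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathcal{D}}
\newcommand{\On}{\mathsf{On}}
\newcommand{\Off}{\mathsf{Off}}
\newcommand{\Masked}{\mathsf{Masked}}
\newcommand{\streach}{\textnormal{\textsf{st-reachability}}}

\title{A Short Proof of Quadratic Lower Bounds for\\ Two-Pass Graph Streaming Algorithms}
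\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that deciding $s$-$t$ reachability in an $n$-vertex directed graph with \textbf{two passes} over its edges takes \textbf{quadratic} space, $\Omega(n^2)$ bits. The same bound follows for bipartite perfect matching and for approximating undirected distances within a factor below $9/7$.

\medskip
Assadi and Raz (FOCS 2020) proved these bounds up to a factor of $2^{\Theta(\sqrt{\log n})}$, using Ruzsa--Szemer\'edi graphs and the information complexity of set intersection. Our proof needs neither tool and does not lose this factor. It uses the rectangle property of protocols and three applications of the one-way lower bound for Index, which we prove in a few lines.
\end{abstract}

\tableofcontents

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in an adversarial order, possibly several times. It tries to answer a question about the graph with far fewer than the $O(n^2)$ bits that suffice to store it. For directed reachability this is known to be essentially impossible with one or two passes, but the two proofs differ greatly in difficulty:
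\begin{itemize}[label=$-$]
\item For \emph{one} pass, an $\Omega(n^2)$ lower bound~\cite{HRR98,FKMSZ08} follows from a brief reduction from the Index problem.
\item For \emph{two} passes, Assadi and Raz~\cite{AR20} proved a lower bound of $n^2/2^{\Theta(\sqrt{\log n})}$. They start from an information cost bound for set disjointness on intersecting inputs~\cite{JKS03}. They amplify it to protocols that only slightly shift the distribution of the common element, and embed many such instances in a Ruzsa--Szemer\'edi (RS) graph~\cite{RS78}. A direct-sum argument and an information-theoretic analysis of two rounds complete the proof.
\end{itemize}
Later work~\cite{CKPSSY21,AS23} handles more passes by adding further machinery to RS graphs. How much of this is needed for two passes? We show that the lower bound for Index is enough.

\subsection{Our Contributions}

\paragraph{Directed reachability.} We give a new proof of the main theorem of~\cite{AR20}, with an optimal bound.

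\begin{result}[Formalized in Theorem~\ref{thm:reach}]
Deciding whether $s$ reaches $t$ in an $n$-vertex directed graph takes $\Omega(n^2)$ bits of space for every randomized two-pass streaming algorithm.
\end{result}

Assadi and Raz derive their streaming bound from a communication game. They show that an advantage of $\eps\in(n^{-1/2},1/2)$ over guessing costs $\Omega(\eps^2n^2/2^{\Theta(\sqrt{\log n})})$ bits~\cite[Theorem~3]{AR20}. We prove a bound of $\Omega(\eps^2n^2)$ for the same game and every $\eps>0$ (Theorem~\ref{thm:game}). Before~\cite{AR20}, the best two-pass bound was about $n^{7/6}$, due to Guruswami and Onak~\cite{GO13}. To our knowledge, an $\Omega(n^2)$ bound was previously known only for one pass.

\paragraph{Matchings and distances.} The standard reductions used in~\cite{AR20} carry the bound over to undirected graphs.

\begin{result}[Formalized in Theorems~\ref{thm:matching} and~\ref{thm:sp}]
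Randomized two-pass streaming algorithms need $\Omega(n^2)$ bits to decide whether a bipartite graph has a perfect matching, and to approximate the $s$-$t$ distance in an undirected graph within a factor below $9/7$.
\end{result}

All three bounds are tight up to a constant factor, since an algorithm can store the adjacency matrix.

\subsection{Our Techniques}

We keep the overall plan of~\cite{AR20}. The stream begins with a uniformly random bipartite graph $X$. The rest of the graph lets $s$ reach exactly one vertex $a$ on the left of $X$, and lets exactly one vertex $b$ on the right of $X$ reach $t$. If the first pass fails to locate $(a,b)$, then the second pass must read $X$ without knowing which edge matters. To hide $a$, the stream presents many sets, then selects one of them and presents a \emph{filter} that meets it only in $a$. The vertex $b$ is hidden symmetrically. We make two changes to this plan.

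\paragraph{Rows in place of induced matchings.} In~\cite{AR20}, each of the many sets is stored in its own induced matching of an RS graph. We store each set as the out-neighborhood of a single vertex, that is, as a row of a matrix $Y$. One edge out of $s$ then selects a row $i$. This removes the RS graph, along with the loss that it causes.

\paragraph{Deleting the intersection.} We never analyze what the algorithm learns about the location of $a$. Instead, we compare the input with one in which the edge $(i,a)$ is missing. We obtain $Y$ from a random matrix by erasing the positions in a random \emph{mask}, and the filter is row $i$ of the mask together with $a$. Given the mask, the edge $(i,a)$ is one of quadratically many fair coins, and it passes by before $i$ and the filter arrive. By the Index bound, the first pass does not notice its deletion. Once the edge is gone, $a$ looks like any other element of the filter. After the same step for $b$, nothing in the graph singles out $(a,b)$, and the Index bound for $X$ finishes the proof.

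The algorithm can notice the deletion when it reads $Y$ for the second time. We therefore begin by averaging out this last part of the computation, using the rectangle property.

\begin{remark*}[\textbf{A third pass}]
Our instances are easy with three passes and $O(n)$ bits: store the selected row numbers and the filters, then find $a$ and $b$, then look up the edge $(a,b)$. The proof therefore does not replace the multi-pass results below.
\end{remark*}

\subsection{Related Work}

The communication game, the eight-layer layout and the use of the rectangle property all come from~\cite{AR20}. Encoding a pointer as the unique common element in one of $n$ pairs of sets is due to Assadi, Chen and Khanna~\cite{ACK19}. Comparing a planted intersection with a disjoint pair is the classical approach to set disjointness, and our mask plays the role of the auxiliary variable in the proofs of Razborov~\cite{Raz92} and Bar-Yossef et al.~\cite{BJKS04}. What we add is the RS-free instance and its analysis by Index alone. The proofs below do not rely on any result from these papers.

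Chen, Kol, Paramonov, Saxena, Song and Yu~\cite{CKPSSY21} extended the $n^{2-o(1)}$ bound to $o(\sqrt{\log n})$ passes. They also argue by indistinguishability, and they use RS graphs, a communication bound for hidden parities, and sorting networks. Lower bounds for approximate matching in two or more passes appear in~\cite{Assadi22,AS23,LNNS26}. For recent algorithms for reachability, see~\cite{HLMT26}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $[m]=\{1,\ldots,m\}$, and $\one_{\mathcal E}$ for the indicator of an event $\mathcal E$. The \emph{sign} of a bit $x$ is $\chi(x):=2x-1$.

\paragraph{Protocols.} The messages of a protocol have fixed lengths, and its \emph{cost} is their total length. Our protocols have three messages, so padding messages of variable length changes the cost by at most a constant factor. Public and private randomness are allowed.

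\subsection{The Index Lower Bound}

Our only tool says that a short message about a random string barely correlates with a random bit of that string. This is the lower bound for Index~\cite{Abl93,KNR95}. We prove it by the usual argument for the maximum of finitely many subgaussian variables (see, e.g.,~\cite{Mas00}).

\begin{lemma}\label{lem:index}
Let $W\in\{0,1\}^N$ and $k\in[N]$ be uniform and independent. Let $M$ be a function of $W$ alone that takes at most $2^c$ values. Then every function $f$ with values in $[-1,1]$ satisfies
\[
\Ex\big[\chi(W_k)\,f(M,k)\big]\le\sqrt{2c/N}.
\]
\end{lemma}
\begin{proof}
For each possible value $\mu$ of $M$, let $S_\mu:=\sum_{\ell=1}^N\chi(W_\ell)f(\mu,\ell)$. The left side equals $\Ex[S_M]/N$. For $\lambda>0$, independence of the bits and $\cosh x\le e^{x^2/2}$ give $\Ex[e^{\lambda S_\mu}]\le e^{\lambda^2N/2}$. By Jensen's inequality,
\[
e^{\lambda\Ex[S_M]}\le\Ex\big[e^{\lambda S_M}\big]\le\sum_\mu\Ex\big[e^{\lambda S_\mu}\big]\le e^{c+\lambda^2N/2}.
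\]
Hence $\Ex[S_M]\le\inf_{\lambda>0}\,(c/\lambda+\lambda N/2)=\sqrt{2cN}$.
\end{proof}

\section{The Communication Game for Reachability}\label{sec:game}

The following game was introduced in~\cite{AR20}.

\begin{problem}[\streach]
The input is a digraph on $n$ known vertices, including $s$ and $t$, with edge set $E_1\sqcup E_2\sqcup E_3$. Alice holds $E_1$ and Bob holds $E_2$.
\begin{enumerate}[label=(\roman*),nosep]
\item Alice sends a message $\Pi_{A1}$, and Bob replies with $\Pi_{B1}$.
\item Both players are shown $E_3$.
\item Alice sends a message $\Pi_{A2}$, and Bob outputs a bit $O$.
\end{enumerate}
The output is correct if it is the indicator that $s$ reaches $t$.
\end{problem}

\begin{theorem}\label{thm:game}
Let $n\ge8$, $m:=\lfloor(n-2)/6\rfloor$ and $\eps\in(0,1/2]$. Any protocol for \streach{} that is correct with probability at least $1/2+\eps$ has cost at least
\[
\eps^2m^2/200=\Omega(\eps^2n^2).
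\]
This holds even if the success probability is only measured on the distribution $\dist$ below.
\end{theorem}

\subsection{A Hard Distribution}

The graph has eight layers. The six inner layers are copies of $[m]$, and any leftover vertices are isolated. In the following diagram, each arrow is labeled by the object that determines its edges:
\[
s\xrightarrow{\ i\ }V_1\xrightarrow{\ Y\ }V_2\xrightarrow{\ P\ }V_3\xrightarrow{\ X\ }U_3\xrightarrow{\ P'\ }U_2\xrightarrow{\ Y'\ }U_1\xrightarrow{\ j\ }t.
\]

\begin{mdframed}
\textbf{The random graph $G$.}
\begin{enumerate}[label=(\arabic*)]
\item Sample matrices $X,R,R',A,A'\in\{0,1\}^{m\times m}$ and indices $i,j,a,b\in[m]$, all uniformly and independently. We call $A$ and $A'$ the \emph{masks}.
\item Erase the masked entries of $R$ and $R'$, and form two \emph{filters}:
\begin{align*}
Y_{uv}&:=R_{uv}\,(1-A_{uv}), & P&:=\{v: A_{iv}=1\}\cup\{a\},\\
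Y'_{uw}&:=R'_{uw}\,(1-A'_{uw}), & P'&:=\{w: A'_{jw}=1\}\cup\{b\}.
\end{align*}
\item $E_1$ contains $(v,w)\in V_3\times U_3$ when $X_{vw}=1$.
\item $E_2$ contains $(u,v)\in V_1\times V_2$ when $Y_{uv}=1$, and $(w,u)\in U_2\times U_1$ when $Y'_{uw}=1$.
\item $E_3$ contains the edge from $s$ to $i\in V_1$ and the edge from $j\in U_1$ to $t$. It also contains $(v,v)\in V_2\times V_3$ for $v\in P$, and $(w,w)\in U_3\times U_2$ for $w\in P'$.
\end{enumerate}
\end{mdframed}

All expectations below are over step (1). We use three events:
\begin{align*}
\On&:\quad A_{ia}=A'_{jb}=0\ \text{ and }\ R_{ia}=R'_{jb}=1 &&(\text{probability }1/16),\\
\Off&:\quad A_{ia}=A'_{jb}=0\ \text{ and }\ R_{ia}=R'_{jb}=0 &&(\text{probability }1/16),\\
\Masked&:\quad A_{ia}=A'_{jb}=1 &&(\text{probability }1/4).
\end{align*}
The \textbf{hard distribution} $\dist$ is the distribution of $(E_1,E_2,E_3)$ conditioned on $\On$.

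\begin{observation}\label{obs:answer}
On the event $\On$, the vertex $s$ reaches $t$ if and only if $X_{ab}=1$.
\end{observation}
\begin{proof}
The vertices of $V_3$ reachable from $s$ are the $v\in P$ with $Y_{iv}=1$. Every $v\in P\setminus\{a\}$ has $A_{iv}=1$, and so $Y_{iv}=0$. On $\On$ we have $Y_{ia}=1$, so $s$ reaches exactly the vertex $a$ of $V_3$. In the same way, $b$ is the only vertex of $U_3$ that reaches $t$.
\end{proof}

\subsection{Setup: Averaging Out Bob's Output}

Consider a protocol of cost $c$ that is correct with probability at least $1/2+\eps$ on $\dist$. By fixing its random bits, we may assume that it is deterministic. We run it on $G$ whether or not $\On$ holds, and write
\[
\Pi:=(\Pi_{A1},\Pi_{B1},\Pi_{A2}),\qquad \delta:=\sqrt{2c}\,/\,m.
\]
Both $\Pi$ and $\Pi_{B1}$ take at most $2^c$ values, and $\delta$ is the bound of Lemma~\ref{lem:index} for $N=m^2$. We first replace Bob's output by a prediction of $X_{ab}$ that sees $E_2$ only through the messages.

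\begin{lemma}\label{lem:predict}
There is a function $g$ with values in $[-1,1]$ such that the random variable
\[
\Phi:=\chi(X_{ab})\cdot g(\Pi,E_3,a,b)
\]
satisfies $\Ex[\Phi\mid\On]\ge2\eps$.
\end{lemma}
\begin{proof}
Let $g(\Pi,E_3,a,b):=\Ex[\chi(O)\mid\On,\Pi,E_3,a,b]$, and let $g$ be zero on tuples that do not occur under $\On$.

Condition on $\On$ and on the values of $E_3,a,b$. The inputs $E_1$ and $E_2$ are still independent, since $X$ is independent of all the other sampled variables and the conditioning involves only those. The pairs $(E_1,E_2)$ that produce a given transcript form a rectangle: $\Pi_{A1}$ and $\Pi_{A2}$ constrain only $E_1$, and $\Pi_{B1}$ constrains only $E_2$. So $E_1$ and $E_2$ remain independent when we also condition on $\Pi$.

Under this conditioning, $X_{ab}$ is a function of $E_1$ and $O$ is a function of $E_2$. We may therefore replace $\chi(O)$ by its conditional mean in the product $\chi(X_{ab})\chi(O)$. Averaging and using Observation~\ref{obs:answer},
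\[
\Ex[\Phi\mid\On]=\Ex[\chi(X_{ab})\chi(O)\mid\On]=2\Pr[O=X_{ab}\mid\On]-1\ge2\eps.\qedhere
\]
\end{proof}

\subsection{Part One: Deleting the Two Planted Edges}

Bob sends his message before $E_3$ is shown, so it says little about the bits $R_{ia}$ and $R'_{jb}$.

\begin{lemma}\label{lem:on-off}
$\Ex[\Phi\mid\On]-\Ex[\Phi\mid\Off]\le16\delta$.
\end{lemma}
\begin{proof}
Let $I$ be the indicator of $A_{ia}=A'_{jb}=0$. Checking the four values of $(R_{ia},R'_{jb})$ shows that $\one_{\On}-\one_{\Off}=I\cdot\big(\chi(R_{ia})+\chi(R'_{jb})\big)/2$. Both events have probability $1/16$, so
\[
\Ex[\Phi\mid\On]-\Ex[\Phi\mid\Off]=8\,\Ex\big[\chi(R_{ia})\,I\,\Phi\big]+8\,\Ex\big[\chi(R'_{jb})\,I\,\Phi\big].
\]
For the first term, fix all the sampled variables except $R$ and $k:=(i,a)$. Then:
\begin{itemize}[label=$-$,nosep]
\item $\Pi_{A1}$ is constant, and $\Pi_{B1}$ is a function of $R$ alone;
\item $I$, $X_{ab}$ and $E_3$ are functions of $k$;
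\item $\Pi_{A2}$ is a function of $\Pi_{B1}$ and $E_3$.
\end{itemize}
Thus $I\,\Phi$ is a function of $(\Pi_{B1},k)$ with values in $[-1,1]$. Lemma~\ref{lem:index}, with $W=R$ and $M=\Pi_{B1}$, gives $\Ex[\chi(R_{ia})\,I\,\Phi]\le\delta$. The second term is bounded in the same way, with $W=R'$ and $k=(j,b)$.
\end{proof}

The graph does not record whether an edge is missing because of its coin or because of the mask.

\begin{observation}\label{obs:off-masked}
$\Ex[\Phi\mid\Off]=\Ex[\Phi\mid\Masked]$.
\end{observation}
\begin{proof}
Fix $i,j,a,b$ and all matrix entries except the four bits $A_{ia},R_{ia},A'_{jb},R'_{jb}$. The fixed data has the same uniform distribution under both events. The filters do not depend on the four bits, since $a\in P$ and $b\in P'$ in any case. Both events give $Y_{ia}=Y'_{jb}=0$. So they give the same $E_1,E_2,E_3$ and the same value of $\Phi$.
\end{proof}

\subsection{Part Two: The Game Without Planted Edges}

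On $\Masked$, adding $a$ and $b$ to the filters changes nothing, so the players' inputs can be generated without looking at $(a,b)$.

\begin{lemma}\label{lem:masked}
$\Ex[\Phi\mid\Masked]\le4\delta$.
\end{lemma}
\begin{proof}
Define $E_3^\circ$ like $E_3$, but with the filters $\{v:A_{iv}=1\}$ and $\{w:A'_{jw}=1\}$. Let $\Pi^\circ$ be the transcript on the input $(E_1,E_2,E_3^\circ)$. Neither depends on $(a,b)$. On $\Masked$ we have $E_3=E_3^\circ$ and $\Pi=\Pi^\circ$, so
\[
\Ex[\Phi\mid\Masked]=4\,\Ex\big[\chi(X_{ab})\cdot\one_{\Masked}\cdot g(\Pi^\circ,E_3^\circ,a,b)\big].
\]
Fix all the sampled variables except $X$ and $k:=(a,b)$. Then $E_3^\circ$ is constant, $\Pi^\circ$ is a function of $X$ alone, and $\one_{\Masked}$ is a function of $k$. Lemma~\ref{lem:index}, with $W=X$ and $M=\Pi^\circ$, bounds the expectation on the right by $\delta$.
\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:game}}

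Applying Lemma~\ref{lem:predict}, Lemma~\ref{lem:on-off}, Observation~\ref{obs:off-masked} and Lemma~\ref{lem:masked} in this order,
\[
2\eps\le\Ex[\Phi\mid\On]\le16\delta+\Ex[\Phi\mid\Off]=16\delta+\Ex[\Phi\mid\Masked]\le20\delta.
\]
Since $\delta=\sqrt{2c}/m$, this gives $c\ge\eps^2m^2/200$. \qed

\section{Graph Streaming Lower Bounds}\label{sec:stream}

The simulation and the reductions in this section are standard and also appear in~\cite{AR20}. We include them to keep the paper self-contained.

\begin{proposition}\label{prop:stream}
Suppose that for each $\ell\in[3]$ a stream $\sigma_\ell$ is computed from $E_\ell$ alone. A two-pass algorithm with $S$ bits of memory can be run on $\sigma_1\circ\sigma_2\circ\sigma_3$ by a protocol for \streach{} of cost $3S$, with Bob obtaining its output.
\end{proposition}
\begin{proof}
The players use public randomness for the random bits of the algorithm, and each message is its current memory state. Alice processes $\sigma_1$ and sends the state. Bob processes $\sigma_2$ and sends it back. Once $E_3$ is shown, Alice processes $\sigma_3$, starts the second pass with $\sigma_1$, and sends the state. Bob finishes with $\sigma_2$ and $\sigma_3$.
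\end{proof}

\subsection{Directed Reachability}

\begin{theorem}\label{thm:reach}
A two-pass streaming algorithm that decides $s$-$t$ reachability in $n$-vertex digraphs with success probability at least $1/2+\eps$ uses $\Omega(\eps^2n^2)$ bits of space. In particular, success probability $2/3$ takes $\Omega(n^2)$ bits.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:stream} with $\sigma_\ell$ listing the edges of $E_\ell$, and then Theorem~\ref{thm:game}.
\end{proof}

The graph $G$ is acyclic, and adding the edge $(t,s)$ creates a cycle exactly when $s$ reaches $t$. The same bound therefore holds for testing acyclicity, and for any multiplicative approximation of the size of a minimum feedback arc set.

\subsection{Bipartite Perfect Matching}

\begin{theorem}\label{thm:matching}
A two-pass streaming algorithm that decides with probability at least $2/3$ whether a bipartite graph on an even number $n$ of vertices has a perfect matching uses $\Omega(n^2)$ bits of space.
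\end{theorem}
\begin{proof}
Draw $G$ from $\dist$ on $n/2+1$ vertices. Build a bipartite graph with a vertex $v^{\mathrm{out}}$ for each $v\ne t$ and a vertex $v^{\mathrm{in}}$ for each $v\ne s$. Join $u^{\mathrm{out}}$ to $v^{\mathrm{in}}$ for each edge $(u,v)$ of $G$, and join $v^{\mathrm{out}}$ to $v^{\mathrm{in}}$ for each $v\notin\{s,t\}$.

An $s$-$t$ path gives a perfect matching: take its edges, and match the two copies of every vertex off the path. Conversely, a perfect matching defines an injective map from the vertices other than $t$ to the vertices other than $s$. Iterating this map from $s$ never repeats a vertex, so it follows edges of $G$ and ends at $t$. Proposition~\ref{prop:stream} and Theorem~\ref{thm:game} now apply, with the edges $v^{\mathrm{out}}v^{\mathrm{in}}$ placed in $\sigma_3$.
\end{proof}

\subsection{Undirected Shortest Path}

\begin{theorem}\label{thm:sp}
Let $d$ denote the $s$-$t$ distance in an $n$-vertex undirected graph. Suppose a two-pass streaming algorithm outputs, with probability at least $2/3$, an estimate that is at least $d$ and, when $d$ is finite, less than $9d/7$. Then it uses $\Omega(n^2)$ bits of space.
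\end{theorem}
\begin{proof}
Draw $G$ from $\dist$ and ignore the directions of its edges. Every edge joins consecutive layers, so an $s$-$t$ path with $q$ backward steps has length $7+2q$. Thus $d=7$ if $s$ reaches $t$ in the digraph, and $d\ge9$ otherwise. A valid estimate is below $9$ exactly in the first case. Proposition~\ref{prop:stream} and Theorem~\ref{thm:game} give the bound.
\end{proof}

\end{document}
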